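\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\id}{\textnormal{id}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Smooth structures on orientable 4-manifolds via Gluck twists]{Smooth structures on orientable 4-manifolds via Gluck twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\emph{Abstract}: This note has two main results. The first is that a Gluck twist can change the smooth structure of a closed, orientable, irreducible 4-manifold while keeping its homeomorphism type. This answers a question of Kasprowski, Powell and Ray. One such manifold can have arbitrarily many Gluck twists that are homeomorphic to it, no two of which are smoothly h-cobordant. The second result is a compact orientable example with infinite cyclic fundamental group and second Betti number three. The smooth structures are distinguished by Rokhlin's theorem, and no gauge theory is used.

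\section{Introduction}

Write $X_S$ for the Gluck twist of a smooth 4-manifold $X$ on a 2-sphere $S$ with trivial normal bundle. Akbulut \cite{Akbulut} showed that this operation can change the smooth structure of $(S^3\widetilde{\times}S^1)\#(S^2\times S^2)$, and more examples are given in \cite{Torres, KPR}. Bais and Torres \cite[Theorem A]{BT} found an example that is irreducible, meaning that every connected sum decomposition has a summand homeomorphic to $S^4$. They twist a sphere in $\R P^2\times S^2$ and obtain an exotic copy of a different manifold, the non-trivial bundle $S(2\gamma\oplus\R)$.

All of these manifolds are non-orientable, and they are told apart by invariants that survive connected sums with $S^2\times S^2$. By a theorem of Gompf \cite{Gompf}, no such invariant distinguishes homeomorphic orientable manifolds. Invariants that can be recovered from a blow-up do not help either, since a Gluck twist is undone by a connected sum with $\CP^2$ or with $\overline{\CP^2}$. Whether Gluck twists can produce an exotic pair of orientable 4-manifolds was asked by Akbulut and Yasui \cite{AY}, and by Kasprowski, Powell and Ray \cite[Question 1.7]{KPR}. Our first main result shows that they can.

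\begin{thm}\label{Theorem A}
For every $N\geq 1$ there is a closed, connected, irreducible, spin smooth 4-manifold $X$ that contains smoothly embedded 2-spheres $S_1,\ldots,S_N$ with trivial normal bundles such that the manifolds
\[X,\ X_{S_1},\ \ldots,\ X_{S_N}\]
are all homeomorphic, and no two of them are smoothly h-cobordant. In particular, no two of them are diffeomorphic.
\end{thm}

Theorem \ref{Theorem A} goes beyond \cite[Theorem A]{BT} in three ways. The manifold is orientable, the twist yields an exotic copy of the very manifold that is being twisted, and the number of smooth structures obtained is arbitrarily large.

The fundamental group of $X$ is complicated, but the change of smooth structure takes place in a small piece, which is the subject of our second result.

\begin{thm}\label{Theorem B}
There is a compact spin smooth 4-manifold $K\simeq S^1\vee S^2\vee S^2\vee S^2$ and a 2-sphere in $\partial K$ such that the twist of $\partial K$ along this sphere extends to a homeomorphism of $K$, but not to a diffeomorphism.

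Moreover, there is a compact orientable smooth 4-manifold $K'\simeq K$ and a 2-sphere $S$ in its interior such that $K'_S$ is homeomorphic but not diffeomorphic to $K'$.
\end{thm}

The smooth structures of Theorem \ref{Theorem A} respond differently to two kinds of stabilization.

\begin{cor}\label{Corollary C}
The closed orientable 4-manifolds of Theorem \ref{Theorem A} become diffeomorphic after a connected sum with one copy of $\CP^2$, and also with one copy of $\overline{\CP^2}$. Their products with $\R$ are pairwise non-diffeomorphic.
\end{cor}

We know of no earlier pair of closed orientable 4-manifolds that are homeomorphic but not smoothly h-cobordant. For comparison, Baykur \cite{Baykur} recently constructed arbitrarily many smooth structures on closed irreducible non-orientable 4-manifolds, and these become diffeomorphic after a product with $\R$.

Two features of Theorem \ref{Theorem A} cannot be improved. A homeomorphism whose Casson-Sullivan invariant vanishes gives a smooth s-cobordism \cite[Proposition 5.4]{HJ}. Hence the smooth manifolds homeomorphic to $X$ fall into at most $|H^3(X;\Z/2)|$ smooth h-cobordism classes. So $N$ cannot be infinite, and $X$ cannot be simply connected. We do not decide whether a Gluck twist can change the diffeomorphism type of a simply connected 4-manifold, such as $S^4$, within its homeomorphism type.

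The idea of the proof is as follows. The twist changes the Rokhlin invariant of a hypersurface of $X$ by $8$. This is the phenomenon behind the fake manifolds of Scharlemann \cite{Scharlemann} and Cappell-Shaneson \cite{CS}, and it amounts to a non-zero Casson-Sullivan invariant. In an orientable manifold such a change can often be absorbed by a self-homeomorphism: Galvin \cite{Galvin} showed that it always can after a sum with $S^2\times S^2$. We prevent this by making the intersection form on $\pi_2$ negative semi-definite, so that self-equivalences have almost no room to act. The piece $K$ is closed up with Davis' reflection trick \cite{Davis}, which was applied to exotic 4-manifolds in \cite{DHHRS}. The signature of a hypersurface is controlled by an argument that goes back to Novikov \cite{Novikov}.

Section \ref{Section Gluck} collects two facts on Gluck twists. The piece $K$ and the homeomorphism of Theorem \ref{Theorem B} are constructed in Sections \ref{Section Block} and \ref{Section Homeo}. Section \ref{Section Signatures} contains two lemmas on signatures. The closed manifold $X$ is assembled in Sections \ref{Section Reflection} and \ref{Section Hyperbolic}, its self-equivalences are studied in Section \ref{Section Unipotent}, and the obstruction is derived in Section \ref{Section Obstruction}. The main results are proven in Section \ref{Section Proofs}.

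\section{Background results, tools and constructions}

A spin manifold is understood to be oriented. We write $\lambda$ for the equivariant intersection form on $\pi_2$, linear in the first variable, and $\rad$ for its radical.

\subsection{Gluck twists}\label{Section Gluck}
Let $\rho_r$, $r\in[-1,1]$, be a loop of rotations of $S^2$ about a fixed axis that generates $\pi_1(SO(3))$ and is constant near its ends. The \emph{twist} along a 2-sphere $\Sigma$ in an oriented 3-manifold is the diffeomorphism $\tau_\Sigma$ given by $(x,r)\mapsto(\rho_r(x),r)$ on a collar $\Sigma\times[-1,1]$ and by the identity elsewhere. Its square is isotopic to the identity. The Gluck twist on $S$ removes $\nu(S)=S^2\times D^2$ and glues it back by the twist along $S^2\times\{pt\}\subset S^2\times S^1$.

\begin{lemma}\label{Lemma Gluck}
Let $X$ be a connected oriented smooth 4-manifold.
\begin{enumerate}
\item Let $K$ be a compact codimension zero submanifold of the interior of $X$, and let $\Sigma\subset\partial K$ be a 2-sphere. Removing $K$ and gluing it back by $\tau_\Sigma$ is the Gluck twist on a parallel copy of $\Sigma$.
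\item Performing Gluck twists on finitely many disjoint spheres in $X$ has the same result as a Gluck twist on a single sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $S^2\times D^2\subset K$ that meets $\partial K$ in the collar of $\Sigma$. Both operations cut $X$ along this collar and reglue it by $\tau_\Sigma$.

For (2) it is enough to treat two spheres. Let $K$ be a regular neighborhood of the spheres and of an arc that joins them. In $\partial K$, parallel copies $\Sigma_1,\Sigma_2$ of the spheres and their tubed sum $\Sigma$ bound a 3-ball with two holes. Center the holes on an axis of the ball. Rotation about this axis gives an isotopy from $\tau_\Sigma$ to $\tau_{\Sigma_1}\tau_{\Sigma_2}$. Now apply (1).
\end{proof}

\subsection{The building block}\label{Section Block}
Let $F$ be the 2-torus with its standard curves $\alpha$ and $\beta$, and let $V=S^1\times F$. Fix $p\in S^1\setminus\{1\}$. Let $W$ be obtained from $V\times[-1,1]$ by attaching a 2-handle along $\{p\}\times\alpha\times\{1\}$ and a 2-handle along $\{p\}\times\beta\times\{-1\}$. Each framing is $-1$ relative to the framing given by $F$, with respect to the boundary orientation. Thus $W$ is a Lefschetz fibration over an annulus with trivial monodromy along the core circle and one critical value on each side of it \cite[Section 8.2]{GS}. It is important that the two handles lie on opposite sides.

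Choose a ball $B^3\subset V$ that misses $\{1\}\times F$ and $S^1\times(\alpha\cup\beta)$. Put
\begin{equation}\label{Definition K}
K:=W\setminus(\textnormal{int}\,B^3\times[-1,1]).
\end{equation}
The boundary of $K$ is the connected sum of the two components of $\partial W$ along the sphere $\Sigma=\partial B^3\times\{0\}$. Let $\tau=\tau_\Sigma$, with support in $\partial B^3\times[-1,1]$. The manifold $K$ has handles of index at most two, so $\pi_1(\partial K)\to\pi_1(K)$ is onto.

The hypersurface
\[P:=\{1\}\times F\times[-1,1]\subset K\]
misses the support of $\tau$, and $\partial P$ consists of one torus on each side of $\Sigma$. Fix a smooth map $u\colon K\to S^1$ that is homotopic to the projection on $(V\setminus\textnormal{int}\,B^3)\times[-1,1]$, is constant on the support of $\tau$, and has $P$ as the regular preimage of $1$.

\begin{lemma}\label{Lemma Block}
The manifold $K$ has the following properties.
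\begin{enumerate}
\item $K\simeq S^1\vee S^2\vee S^2\vee S^2$, and $u$ identifies $\pi_1(K)$ with $\Z=\langle t\rangle$.
\item The $\Z[t^{\pm1}]$-module $\pi_2(K)=H_2(\widetilde K)$ has a basis $a,b_1,b_2$, where $a$ is the class of a lift of $F$, with
\[a\in\rad,\qquad\lambda(b_i,b_j)=-\delta_{ij}(1-t)(1-t^{-1}).\]
\item A suitably oriented lift of $\Sigma$ represents $(1-t)a$.
\item Every spin structure on $K$ induces on $F$ the spin structure of Arf invariant one.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to homotopy, $K$ is the 2-skeleton of $V$ with 2-cells attached along $\alpha$ and $\beta$. Collapsing these two cells gives (1). It also shows that $H_2(\widetilde K)$ is free on the classes $a,b_1,b_2$ that come from the tori $F$, $S^1\times\alpha$ and $S^1\times\beta$.

Let $D_m$, $m\in\Z$, be the lifts of the core of the handle on $\alpha$. The class $b_1$ is represented by $D_0$, $-D_1$ and the annulus between them in $\R\times F\times\{1\}$. Parallel copies of $\alpha$ in $\R\times F$ do not link, and the framings are $-1$. So a class $\sum c_mD_m$ with $\sum c_m=0$ has square $-\sum c_m^2$. This gives $\lambda(b_1,b_1)$, and $b_2$ is treated in the same way. The classes $a$, $b_1$, $b_2$ and their translates lie at the levels $0$, $1$, $-1$, and $F$ can be pushed off itself. This proves (2).

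The region between two consecutive lifts of $\{1\}\times F$ in $\R\times F$ contains one lift of $B^3$, which gives (3). Finally, a spin structure on $K$ extends over 2-handles whose framings differ from the framing of $F$ by one. It therefore induces the non-bounding structure on both $\alpha$ and $\beta$, which is (4).
\end{proof}

\subsection{Extending the twist by a homeomorphism}\label{Section Homeo}
We use two results on a compact spin 4-manifold $K$ with $\pi_1(K)=\Z$. The normal invariants relative to the boundary form the group
\[[K/\partial K,G/TOP]\cong H^4(K,\partial K;\Z)\oplus H^2(K,\partial K;\Z/2).\]
The first component measures a difference of signatures, and it vanishes for a homotopy equivalence. Let $\eta$ be the Hopf map.

$\bullet$ For $x\in\pi_2(K)$, let $p_x\colon K\to K\vee S^4\to K$ pinch off a 4-sphere and map it by $x\circ\eta^2$. This is a homotopy equivalence whose normal invariant is the Poincar\'e dual of $x \bmod 2$ \cite[Theorem 5.1]{CH}, \cite[Theorem 18]{KT}.

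$\bullet$ A homotopy equivalence $K\to K$ that is a homeomorphism on the boundary and has trivial normal invariant is homotopic relative to the boundary to a homeomorphism. Indeed, the surgery sequence is exact for the group $\Z$ \cite[Theorems 7.1A and 11.3A]{FQ}, and $Wh(\Z)=0$. The group $L_5(\Z[\Z])\cong\Z$ \cite{Shaneson} acts trivially on the structure set, since its generator is realized by the product of a circle with the topological $E_8$ normal map.

For simply connected manifolds, twists along boundary spheres are related to the homeomorphisms of Orson and Powell \cite{OP} that change a relative spin structure. In our case we argue directly. Fix a base point in $\partial K$ outside the support of $\tau$.

\begin{proposition}\label{Proposition Homeo}
There is a homeomorphism $h\colon K\to K$ with $h|_{\partial K}=\tau$ that induces the identity on $\pi_1(K)$ and on $\pi_2(K)$.
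\end{proposition}

\begin{proof}
Let $i\colon\partial K\to K$ be the inclusion. We first show that $i\circ\tau\simeq i$. All homotopies will fix the base point. For $z\in\pi_3(K)$, let $i+z$ be the map obtained by altering $i$ by $z$ on a small ball. The ball can be dragged around a loop in $\partial K$ that represents $t$. Hence the homotopy class of $i+z$ depends only on the image of $z$ in $\pi_3(K)/(t-1)\pi_3(K)$.

The loop $\rho$ fixes a pole. As a loop of based maps $S^2\to S^2$ it represents $\pm\eta\in\pi_3(S^2)$. Therefore $i\circ\tau\simeq i\pm[\Sigma]\circ\eta$. We have $(x+y)\circ\eta=x\circ\eta+y\circ\eta+[x,y]$ and $[x,x]=2(x\circ\eta)$, where the brackets are Whitehead products. By Lemma \ref{Lemma Block}(3),
\begin{equation}\label{Hopf}
[\Sigma]\circ\eta=a\circ\eta+t(a\circ\eta)-[a,ta]\equiv[a,(1-t)a]\mod(t-1)\pi_3(K).
\end{equation}

We claim that $i\simeq i+[a,y]$ for every $y\in\pi_2(K)$. Take a copy of $F$ in $\partial K$. The map $\pi_1(F)\to\pi_1(K)$ is trivial, so $i|_F\simeq a\circ c$, where $c\colon F\to S^2$ collapses the 1-skeleton. Let $F\times D^2$ be a tubular neighborhood of $F\times\{1/2\}$ in $\partial K\times[0,1]$. We may assume that the constant homotopy of $i$ is equal to $(x,w)\mapsto a(c(x))$ on $F\times D^2$. Replace it there by the composition
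\[F\times D^2\longrightarrow S^2\times S^2\dashrightarrow S^2\vee S^2\xrightarrow{\ a\vee y\ }K.\]
The first map is the product of $c$ with the collapse of $\partial D^2$. The second is the retraction defined outside an open 4-ball. The new map agrees with the old one on $F\times\partial D^2$. It is defined on $\partial K\times[0,1]$ minus an open 4-ball, and on the boundary of that ball it represents $\pm[a,y]$. Joining the ball to $\partial K\times\{1\}$ by a tube gives a homotopy from $i$ to $i\pm[a,y]$. Since $y$ may be replaced by $-y$, the claim follows.

The claim and (\ref{Hopf}) give $i\circ\tau\simeq i$. By homotopy extension, $\id_K$ is homotopic to a map $g\colon K\to K$ with $g|_{\partial K}=\tau$. This is a homotopy equivalence that induces the identity on $\pi_1$ and $\pi_2$. Its normal invariant lies in $H^2(K,\partial K;\Z/2)\cong H_2(K;\Z/2)$, and every class in this group is spherical. Choose $x\in\pi_2(K)$ that represents it. The map $p_x$ is the identity outside a ball, so it acts trivially on $\pi_1$, $\pi_2$ and cohomology. By the composition formula for normal invariants, $p_x\circ g$ has trivial normal invariant. It is therefore homotopic relative to the boundary to a homeomorphism $h$.
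\end{proof}

We may and do assume that $h$ and $u$ are products on a collar of $\partial K$.

\subsection{Rokhlin invariants and signatures of hypersurfaces}\label{Section Signatures}
The Rokhlin invariant $\mu(H,s)\in\Z/16$ of a closed spin 3-manifold is the signature of a compact smooth spin 4-manifold that it bounds. For the 3-torus with the non-bounding structure on each circle factor it is $8$ \cite[Chapter V]{Kirby}. The following consequence is well known.

\begin{lemma}\label{Lemma Rokhlin}
Let $F$ be a torus in a closed spin 3-manifold $(H,s)$ whose induced spin structure has Arf invariant one. Then $\mu(H,s+\PD[F])=\mu(H,s)+8$.
\end{lemma}

\begin{proof}
Remove an open tubular neighborhood of $F\times\{1/2\}$ from $H\times[0,1]$. The result has signature zero by Novikov additivity. Change its spin structure by the class dual to $F\times[1/2,1]$. The boundary now consists of $(H,s)$, $(H,s+\PD[F])$, and $F\times S^1$ with the non-bounding structure on every factor.
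\end{proof}

For a space with a class $\theta\in H^1(\,\cdot\,;\Z)$, let $\Q^-$ be the rank one local system with holonomy $(-1)^\theta$. Write $\sigma(Z;\Q^-)$ for the signature of a compact oriented topological 4-manifold with these coefficients. Suppose that $Z$ is closed and that $\theta$ is dual to a bicollared hypersurface. The associated double cover consists of two copies of $Z$ cut open, so its signature is $2\sigma(Z)$. Its signature is also $\sigma(Z)+\sigma(Z;\Q^-)$. Hence
\begin{equation}\label{Twisted}
\sigma(Z;\Q^-)=\sigma(Z).
\end{equation}

\begin{lemma}\label{Lemma Novikov}
Let $T$ be a compact oriented topological 5-manifold with a class $\theta\in H^1(T;\Z)$. Let $u\colon T\to S^1$ be transverse to $1$, put $Z=u^{-1}(1)$, and let $T_u$ be the infinite cyclic cover. If $H_2(T_u;\Q^-)=0$, then $\sigma(Z;\Q^-)=0$.
\end{lemma}

\begin{proof}
Use coefficients in $\Q^-$. A lift of $Z$ cuts $T_u$ into two halves $T^\pm$. By Mayer-Vietoris, $H_2(Z)\to H_2(T^+)\oplus H_2(T^-)$ is onto. So $H_2(Z)$ is the sum of the kernels of the two maps $H_2(Z)\to H_2(T^\pm)$. Both kernels are isotropic, since $Z$ lies in the boundary of $T^\pm$. A form that is spanned by two isotropic subspaces has signature zero.
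\end{proof}

We will check the hypothesis in the following way. Suppose that $T_u$ is homotopy equivalent to the mapping torus of a map $f\colon X_u\to X_u$, and that $\theta$ is pulled back from the base circle. By the Wang sequence,
\begin{equation}\label{Wang}
H_2(T_u;\Q^-)=0\quad\text{if $f_*+1$ is invertible on $H_1(X_u;\Q)$ and $H_2(X_u;\Q)$.}
\end{equation}
This condition holds when $f_*-1$ is nilpotent on both groups.

\subsection{Closing up by reflections}\label{Section Reflection}
A \emph{block} in an oriented 4-manifold is a copy of $K$ that is smoothly embedded with its given orientation. The usual reflection trick would produce mirror images of $K$, and with them an indefinite form on $\pi_2$. We avoid this by filling the mirrored chambers with an aspherical manifold.

\begin{proposition}\label{Proposition U}
There is a closed connected spin smooth 4-manifold $U$ with finitely many disjoint blocks that satisfies the following properties.
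\begin{enumerate}
\item Each block is $\pi_1$-injective. The reduced homology of $\widetilde U$ is the direct sum of the groups $H_2(\widetilde K)$, one for each lift of a block.
\item Some class in $H^1(U;\Z)$ restricts to $u$ on one of the blocks.
\item No subgroup of $\pi_1(U)$ is isomorphic to the fundamental group of a closed orientable hyperbolic 4-manifold.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Two fillings of one 3-manifold.} The K3 surface is a Lefschetz fibration over $S^2$ with fiber $F$ and 24 critical values. There is a disc $\Delta$ of regular values, joined to the critical values by disjoint arcs, whose vanishing cycles are $\alpha,\beta,\alpha,\beta,\ldots$ \cite[Chapter 8]{GS}. Replace $\Delta\times F$ by $\Delta'\times F$, where $\Delta'$ has genus 12 and one boundary component. The resulting Lefschetz fibration $E$ is spin, because a spin structure on $\Delta'$ restricts to the bounding structure on $\partial\Delta'$.

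In the $j$th handle of $\Delta'$ choose a non-separating circle. Join its two sides to the critical values numbered $2j-1$ and $2j$ by extending the given arcs. This can be done disjointly for $j=1,\ldots,12$. A regular neighborhood of the $j$th circle and its two arcs is an annulus with preimage $W$. We obtain disjoint blocks $K^1,\ldots,K^{12}\subset E$. The complement of the annuli is a connected surface with boundary. The exterior $E^\circ$ of the blocks is a torus bundle over this surface with twelve 1-handles attached. It is therefore aspherical, and $\pi_1(E^\circ)$ contains $\Z^2$.

Form $K_+=K^1\natural\cdots\natural K^{12}$. Form $K_-$ by attaching eleven 1-handles to $E^\circ$ at the corresponding points. Then $K_-$ is aspherical, and $Y:=\partial K_+=-\partial K_-$ is connected. The spin structure of $E$ induces one on $K_+\cup_YK_-$. A class pulled back from the base of $E$ induces a class in $H^1(K_+\cup_YK_-;\Z)$ that restricts to $u$ on $K^1$.

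\emph{Reflections.} Choose a smooth flag triangulation of $Y$ with vertex set $I$. Make $Y\times[0,1]$ into a manifold with corners whose faces in $Y\times\{1\}$ are the dual cells of the vertices; see \cite{Davis} and \cite[Section 3]{DHHRS}. Let $\varrho_i\geq0$ be a defining function of the $i$th face, and put
\[Q:=\{(x,z)\in(Y\times[0,1])\times\R^I: z_i^2=\varrho_i(x)\text{ for all }i\in I\}.\]
This is the union of $2^{|I|}$ reflected copies of $Y\times[0,1]$, indexed by the signs $e\in\{\pm1\}^I$ of the $z_i$. It is a compact connected smooth 4-manifold, and it has one boundary component $Y_e\cong Y$ for each $e$.

The defining equations are independent, so their gradients frame the normal bundle of $Q$. Hence $Q$ inherits a spin structure from $Y\times[0,1]$, which we regard as a collar of $Y$ in $K_-$. Near $Y_e$ the framing is homotopic to $(e_i\,\partial/\partial z_i)_{i\in I}$. The collar of $Y_e$ therefore has the given spin structure if $\prod e_i=1$, and the opposite one if $\prod e_i=-1$. Glue a copy of $K_+$ to $Y_e$ in the first case and a copy of $K_-$ in the second. The result is a closed spin manifold $U$, in which every copy of $K_\pm$ has its given orientation. The blocks of $U$ are those in the copies of $K_+$.

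The projection $Q\to Y$ and the identity maps of the fillings define a map $U\to K_+\cup_YK_-$. Pulling back along it gives (2).

Let $\mathcal W$ be the right-angled Coxeter group of the triangulation. The homomorphism $\mathcal W\to\{\pm1\}^I$ determines a covering of $Q$ whose chambers are indexed by $\mathcal W$, and this extends to a covering $\widehat U\to U$. Davis showed that, when the chambers are ordered by word length, each one meets the union of the previous ones in a 3-ball in its boundary \cite{Davis}, \cite[Lemmas 3.1--3.3]{DHHRS}. This statement only involves the collars $Y\times[0,1]$, so it holds for any fillings. Thus $\widehat U$ is an infinite boundary connected sum of copies of $K_+$ and $K_-$. Hence all of these are $\pi_1$-injective, and $\widetilde U$ is a tree-like boundary connected sum of copies of $\widetilde K$ and of the contractible manifold $\widetilde K_-$. This gives (1).

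By (1), $\pi_2(U)$ is a free $\Z[\pi_1(U)]$-module and $\widetilde U$ has no other reduced homology. For a subgroup $D\subset\pi_1(U)$, the spectral sequence of the covering gives an exact sequence
\[H_4(\widetilde U/D)\to H_4(D)\to H_1(D;\pi_2(U))=0.\]
If $D$ has infinite index, then $\widetilde U/D$ is not compact and $H_4(D)=0$. If $D$ has finite index, then it contains $\Z^2$. In neither case is $D$ a group as in (3).
\end{proof}

\subsection{Sums with hyperbolic manifolds}\label{Section Hyperbolic}
We have no control over the automorphisms of $\pi_1(U)$. We gain it by amalgamating with rigid groups.

\begin{lemma}\label{Lemma Hyperbolic}
There is a constant $c$ with the following property. For every $m\geq2$ there is a closed spin hyperbolic 4-manifold $A$ such that $B=\pi_1(A)$ retracts onto a malnormal free subgroup $\Phi$ of rank $m$, and $|\Out(B)|\leq cm$.
\end{lemma}

\begin{proof}
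The commutator subgroup of the reflection group of the right-angled 120-cell is the fundamental group of a closed hyperbolic 4-manifold $A_0$. This manifold is described by equations $z_i^2=\varrho_i(x)$ over the 120-cell, so it is spin by the argument used for $Q$. Three pairwise disjoint facets give a retraction of the reflection group onto $\Z/2*\Z/2*\Z/2$, whose commutator subgroup is free of rank five. Hence $\pi_1(A_0)$ maps onto a free group of rank two.

The preimage of a subgroup of index $m-1$ defines a covering $A\to A_0$ of degree $m-1$. Its group $B$ maps onto a free group of rank $m$, and a section gives a retraction $r\colon B\to\Phi$. By Mostow rigidity, $\Out(B)$ is the isometry group of $A$. Volumes of hyperbolic 4-orbifolds have a positive lower bound \cite{KM}, so the order of this group is at most a constant times the volume of $A$.

Suppose that $1\neq w\in\Phi$ and $bwb^{-1}\in\Phi$. Then $r(b)^{-1}b$ centralizes $w$ and lies in the kernel of $r$. The centralizer of $w$ is infinite cyclic, and $r$ is injective on it because $r(w)=w$. Hence $b=r(b)\in\Phi$, and $\Phi$ is malnormal.
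\end{proof}

Let $\pi_1(U)$ be generated by $k_0$ elements. Fix $n\geq1$, put $k=nk_0$, and set
\[M:=(\#^nU)\,\#\,(\#^{k+2}S^1\times S^3),\qquad G:=\pi_1(M)=\pi_1(U)^{*n}*\Phi_0.\]
Here $\Phi_0$ is free on $x,y,z_1,\ldots,z_k$. Let $g_1,\ldots,g_k$ generate $\pi_1(U)^{*n}$, and let
\[\Phi_1:=\langle x,\,y,\,g_1z_1,\ldots,g_kz_k\rangle.\]
This is the image of $\Phi_0$ under an automorphism of $G$. So $\Phi_0$ and $\Phi_1$ are free of rank $k+2$ and are retracts of $G$. Together they generate $G$.

Represent the bases of $\Phi_0$ and $\Phi_1$ by disjoint wedges of circles $R_0,R_1\subset M$. By general position they miss the blocks. Take $A$ from Lemma \ref{Lemma Hyperbolic} with $m=k+2$, and represent a basis of $\Phi$ by a wedge of circles $R\subset A$. Define
\begin{equation}\label{Definition X}
X:=(A\setminus\nu(R))\cup(M\setminus\nu(R_0\sqcup R_1))\cup(A\setminus\nu(R)).
\end{equation}
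The gluing maps are restrictions of orientation-reversing diffeomorphisms $\nu(R_j)\to\nu(R)$ that match the circles. After twisting along the cocores of the 1-handles, they also match the spin structures. Thus $X$ is a closed spin manifold, and
\[\pi:=\pi_1(X)=B_0*_{\Phi_0}G*_{\Phi_1}B_1,\]
where $B_0$ and $B_1$ are copies of $B$. These two subgroups generate $\pi$. For $j=1,\ldots,n$, let $K_j\subset X$ be the block of Proposition \ref{Proposition U}(2) in the $j$th copy of $U$.

\begin{proposition}\label{Proposition X}
The manifold $X$ has the following properties.
\begin{enumerate}
\item The $\Z\pi$-module $\pi_2(X)$ is generated by $\rad$ and finitely many classes $b_i$ with $\lambda(b_i,b_j)=-\delta_{ij}(1-\gamma_i)(1-\gamma_i^{-1})$, where each $\gamma_i\in\pi$ has infinite order.
\item For each $j$ there is a map $X\to S^1$ that equals $u$ on $K_j$ and is a constant other than $1$ on $K_l$ for $l\neq j$.
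\item For each of the two copies of $A\setminus\nu(R)$ there is a map $X\to A$ that is the identity on this copy and sends the rest of $X$ into $\nu(R)$.
\item $|\Out(\pi)|\leq2c^2(k+2)^2$.
\item Every manifold homeomorphic to $X$ is irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The universal cover of $X$ is a tree of copies of the universal covers of the three pieces of (\ref{Definition X}). They are glued along the universal covers of the hypersurfaces $\partial\nu(R)$, which are simply connected. By Mayer-Vietoris, $H_2(\widetilde X)$ is generated by classes from the pieces. The second homology of the cover of a piece maps onto $H_2(\widetilde M)$ or onto $H_2(\widetilde A)=0$, and the kernel is generated by classes from its boundary. Proposition \ref{Proposition U}(1) shows that $H_2(\widetilde M)$ is generated by lifts of blocks. So $H_2(\widetilde X)$ is generated by lifts of blocks and by classes from the gluing hypersurfaces. The latter can be pushed off all of these generators, so they lie in $\rad$. Now apply Lemma \ref{Lemma Block}(2). The element $\gamma_i$ generates the fundamental group of a block, which injects into $\pi$.

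(2) The retractions $B_j\to\Phi_j$ give a retraction $\pi\to G$. Hence the class of Proposition \ref{Proposition U}(2) on the $j$th copy of $U$, extended by zero to $M$, extends to $X$.

(3) The composition $G*_{\Phi_1}B_1\to G\to\Phi_0$ of retractions is the identity on $\Phi_0$. Since $\nu(R)$ is aspherical, it is induced by a map into $\nu(R)$ that extends the inclusion of $\partial\nu(R)$. The other copy is treated in the same way.

(4) Let $D\cong B$ act without inversions on a tree with free edge stabilizers. The Mayer-Vietoris sequence of the action and $H_4(D)\neq0$ show that some vertex stabilizer has non-zero $H_4$. That stabilizer has finite index in $D$, so $D$ has a finite orbit and fixes a vertex.

Apply this to a subgroup $D\subset\pi$ isomorphic to $B$, using first the Bass-Serre tree $\mathcal T$ of $\pi$ and then that of the free product $G$. By Proposition \ref{Proposition U}(3), $D$ is conjugate into $B_0$ or $B_1$. It has finite index there since $H_4(D)\neq0$, and the index is one since $\chi(B)\neq0$. Therefore a subgroup of index at most two in $\Out(\pi)$ preserves the conjugacy classes of $B_0$ and $B_1$. Each $B_j$ fixes a unique vertex of $\mathcal T$, so it is its own normalizer. We obtain a homomorphism from this subgroup to $\Out(B_0)\times\Out(B_1)$, and it remains to show that it is injective.

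Suppose that an automorphism is conjugation by $c_j$ on $B_j$ for $j=0,1$. Then $w=c_0^{-1}c_1$ commutes with $x$ and $y$, which lie in $B_0\cap B_1$. By malnormality, $x$ fixes at most one edge at any vertex of $\mathcal T$ whose stabilizer is conjugate to $B_0$ or $B_1$. So the fixed subtree of $x$ contains just one vertex of the remaining type, the one stabilized by $G$. Since $w$ preserves this subtree, $w\in G$. In $G$ the centralizers of $x$ and $y$ are $\langle x\rangle$ and $\langle y\rangle$, so $w=1$. The automorphism is inner, because $B_0$ and $B_1$ generate $\pi$.

(5) In the tree of a free product decomposition of $\pi$, both $B_0$ and $B_1$ fix a vertex. It is the same vertex, because $B_0\cap B_1\neq1$. So $\pi$ is freely indecomposable, and any connected sum decomposition has a simply connected summand. By (1), the integral intersection form of $X$ vanishes on spherical classes. That summand is therefore a homotopy sphere, and it is homeomorphic to $S^4$ \cite{FQ}.
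\end{proof}

\subsection{Self-equivalences of $X$}\label{Section Unipotent}
Here is where semi-definiteness is used.

\begin{lemma}\label{Lemma Unipotent}
Let $f\colon X\to X$ be a based homotopy equivalence that induces the identity on $\pi$. Then $f$ preserves the orientation, and $(f_*-1)^2=0$ on $\pi_2(X)$. For every infinite cyclic cover $X_u$, the based lift of $f$ satisfies $(f_*-1)^3=0$ on $H_1(X_u)$ and $H_2(X_u)$.
\end{lemma}

\begin{proof}
A map $r\colon X\to A$ as in Proposition \ref{Proposition X}(3) has degree $\pm1$, and $r\circ f\simeq r$ since $A$ is aspherical. So $f$ has degree one, and $f_*$ is an isometry of $\lambda$. Consider the natural exact sequence
\[0\to H^2(\pi;\Z\pi)\to H^2(X;\Z\pi)\to\Hom_{\Z\pi}(\pi_2(X),\Z\pi)\to H^3(\pi;\Z\pi).\]
Poincar\'e duality identifies $H^2(X;\Z\pi)$ with $\pi_2(X)$, and the middle map with $v\mapsto\lambda(\,\cdot\,,v)$. The map $f$ acts trivially on the cohomology of $\pi$. This has two consequences. First, $f_*$ is the identity on $\rad$. Second, for every $\xi\in\Hom_{\Z\pi}(\pi_2(X),\Z\pi)$ there is a $v\in\pi_2(X)$ with
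\begin{equation}\label{Variation}
\xi\circ f_*-\xi=\lambda(\,\cdot\,,v).
\end{equation}

Put $d_i=(1-\gamma_i)(1-\gamma_i^{-1})$. Since $\gamma_i$ has infinite order, $1-\gamma_i$ is not a zero divisor in $\Z\pi$. So the $b_i$ are a basis of $\pi_2(X)/\rad$. Write $f_*b_j\equiv\sum_im_{ji}b_i$ modulo $\rad$. Apply (\ref{Variation}) to the $j$th coordinate function and evaluate at $b_j$. This gives
\[m_{jj}\in1+d_j\Z\pi.\]
Let $\|\cdot\|^2$ denote the sum of the squares of the coefficients of an element of $\Z\pi$. The coefficient of $1\in\pi$ in the equation $\lambda(f_*b_j,f_*b_j)=-d_j$ gives
\begin{equation}\label{Norm}
\sum_i\|m_{ji}(1-\gamma_i)\|^2=2.
\end{equation}

Write $t=\gamma_j$, and let $q(t)$ be the part of $m_{jj}$ that is supported on $\langle t\rangle$. Then $q\equiv1\bmod(1-t)^2$. The part of $m_{jj}(1-t)$ supported on $\langle t\rangle$ is $q(1-t)$. It is non-zero and its coefficients add up to zero, so it contributes at least $2$ to (\ref{Norm}). Hence $m_{ji}=0$ for $i\neq j$, $m_{jj}=q$, and $q(1-t)=t^l-t^{l'}$ for some integers $l,l'$. The condition $q(1)=1$ gives $l'=l+1$, so $q=t^l$. The condition $q'(1)=0$ gives $l=0$. Thus $f_*$ is the identity on $\pi_2(X)/\rad$, and $(f_*-1)^2=0$.

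Finally, let $\pi_u=\pi_1(X_u)$. We have $H_1(X_u)=H_1(\pi_u)$ and an exact sequence $\pi_2(X)\to H_2(X_u)\to H_2(\pi_u)\to0$. The last claim follows, since $f$ acts trivially on $H_*(\pi_u)$.
\end{proof}

\subsection{An obstruction to smooth h-cobordisms}\label{Section Obstruction}
Let $X^\circ$ be the complement in $X$ of the interiors of $K_1,\ldots,K_n$. For $\varepsilon\in\{0,1\}^n$, let $X_\varepsilon$ be obtained by gluing each $K_j$ back to $X^\circ$ by $\tau^{\varepsilon_j}$. Proposition \ref{Proposition Homeo} gives a homeomorphism
\[h_\varepsilon\colon X_\varepsilon\to X\]
that is the identity on $X^\circ$ and is $h^{\varepsilon_j}$ on $K_j$. We use it to identify $\pi_1(X_\varepsilon)$ with $\pi$. An h-cobordism $C$ from $X_\varepsilon$ to $X_{\varepsilon'}$ then determines an element $o(C)\in\Out(\pi)$.

The twist $\tau$ lifts to the spin structure of $\partial K$. The lift is the identity on one side of $\Sigma$ and the non-trivial deck transformation on the other, because $\rho$ generates $\pi_1(SO(3))$. Gluing by this lift gives a spin structure $s_\varepsilon$ on $X_\varepsilon$ that agrees on $X^\circ$ with the spin structure of $X$. It is the only such structure, since $\pi_1(X^\circ)\to\pi$ is onto. In particular, the homeomorphisms $h_\varepsilon$ preserve spin structures.

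\begin{proposition}\label{Proposition Obstruction}
If $C$ is a smooth h-cobordism from $X_\varepsilon$ to $X_{\varepsilon'}$ with $o(C)=1$, then $\varepsilon=\varepsilon'$.
\end{proposition}

\begin{proof}
Suppose not. We may assume that $\varepsilon_1=0$ and $\varepsilon'_1=1$. Put $g=h_\varepsilon^{-1}\circ h_{\varepsilon'}$. Form the closed topological 5-manifold
\[T:=C\cup(X_{\varepsilon'}\times[0,1]),\]
where $(x,0)$ is glued to $x\in\partial C$ and $(x,1)$ is glued to $g(x)\in\partial C$. Since $o(C)=1$, the manifold $T$ is homotopy equivalent to the mapping torus of a map $f$ as in Lemma \ref{Lemma Unipotent}. So $T$ is orientable and $\pi_1(T)=\pi\times\Z$. Let $\theta\in H^1(T;\Z)$ be the class dual to $X_{\varepsilon'}$.

\emph{Step 1: $C$ is a spin cobordism from $s_\varepsilon$ to $s_{\varepsilon'}$.} The structure $s_\varepsilon$ extends over $C$, and it induces $s_{\varepsilon'}+v$ on the other end for some $v\in H^1(X;\Z/2)$. Since $g$ preserves spin structures, $w_2(T)$ is the image of $v$ under the Wang homomorphism. By Wu's formula, for every $\omega\in H^3(T;\Z/2)$,
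\begin{equation}\label{Wu}
\langle Sq^2\omega,[T]\rangle=\langle w_2(T)\cup\omega,[T]\rangle=\langle v\cup\omega|_X,[X]\rangle.
\end{equation}
Let $\ell$ be a loop in one of the copies of $A\setminus\nu(R)$, and let $r\colon X\to A$ be the map of Proposition \ref{Proposition X}(3). It extends to $T$, because $A$ is aspherical and $\pi_1(T)=\pi\times\Z$. Take $\omega=r^*\PD[\ell]$. Then $Sq^2\omega=0$ since $H^5(A;\Z/2)=0$, and $\omega|_X$ is Poincar\'e dual to $\ell$ in $X$. So (\ref{Wu}) gives $v(\ell)=0$. Such loops generate $H_1(X)$, and hence $v=0$.

\emph{Step 2: a hypersurface.} Take a smooth map $u\colon X\to S^1$ as in Proposition \ref{Proposition X}(2) for $j=1$, with $1$ as a regular value. Since $u\circ\tau=u$ on the boundaries of $K_1,\ldots,K_n$, it defines maps on $X_\varepsilon$ and on $X_{\varepsilon'}$. In both cases the preimage of $1$ is the closed 3-manifold
\[H=H^\circ\cup P,\qquad H^\circ\subset X^\circ,\quad P\subset K_1.\]
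The structures $s_\varepsilon$ and $s_{\varepsilon'}$ agree on $H^\circ$ and on $P$. Their gluings differ along exactly one of the two tori of $\partial P$. Hence $s_{\varepsilon'}|_H=s_\varepsilon|_H+\PD[F]$. Lemmas \ref{Lemma Block}(4) and \ref{Lemma Rokhlin} give
\begin{equation}\label{Eight}
\mu(H,s_{\varepsilon'})=\mu(H,s_\varepsilon)+8.
\end{equation}

We extend $u$ over $T$. Outside $K_1\times[0,1]$, we let it be independent of the second coordinate of $X_{\varepsilon'}\times[0,1]$. On $K_1\times[0,1]$ we use a homotopy from $u$ to $u\circ h$ relative to $\partial K$, which exists since $H^1(K,\partial K)\cong H_3(K)=0$. By topological transversality \cite[Section 9.5]{FQ}, we may take it transverse to $1$. We then extend smoothly and transversely over $C$, in such a way that the class of $u$ vanishes on the factor $\Z$ of $\pi_1(T)$. The preimage of $1$ is a closed oriented 4-manifold
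\[Z=Z_C\cup Z_g,\qquad Z_g=Z_K\cup(H^\circ\times[0,1]),\]
where $Z_C\subset C$ is smooth and $Z_K\subset K_1\times[0,1]$.

\emph{Step 3: $\sigma(Z)=0$.} The cover $T_u$ is homotopy equivalent to the mapping torus of the based lift of $f$ to $X_u$. Lemma \ref{Lemma Unipotent} and (\ref{Wang}) give $H_2(T_u;\Q^-)=0$. By Lemma \ref{Lemma Novikov} and (\ref{Twisted}), $\sigma(Z)=0$.

\emph{Step 4: $\sigma(Z_g)=0$.} Glue the two ends of $Z_g$ together by $g$. This gives a closed manifold
\[\widehat Z_g=\widehat Z_K\cup_{\partial P\times S^1}(H^\circ\times S^1)\]
with the same signature as $Z_g$. Here $\widehat Z_K$ is the preimage of $1$ in the mapping torus of $h\colon K\to K$. The corresponding infinite cyclic cover is the mapping torus of the based lift of $h$ to $\widetilde K$, which acts as the identity on homology by Proposition \ref{Proposition Homeo}. So $\sigma(\widehat Z_K;\Q^-)=0$ by (\ref{Wang}) and Lemma \ref{Lemma Novikov}. The homology of $H^\circ\times S^1$ and of $\partial P\times S^1$ with coefficients in $\Q^-$ vanishes. Using (\ref{Twisted}), we conclude that
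\[\sigma(Z_g)=\sigma(\widehat Z_g;\Q^-)=\sigma(\widehat Z_K;\Q^-)=0.\]

Steps 3 and 4 and Novikov additivity give $\sigma(Z_C)=0$. By Step 1, $Z_C$ is a smooth spin cobordism from $(H,s_\varepsilon)$ to $(H,s_{\varepsilon'})$. These two spin 3-manifolds therefore have the same Rokhlin invariant, which contradicts (\ref{Eight}).
\end{proof}

\section{Proofs of main results}\label{Section Proofs}

\subsection{Closed orientable examples: Proof of Theorem \ref{Theorem A}}
Let $X$ be the manifold (\ref{Definition X}). It is closed and spin, and it is irreducible by Proposition \ref{Proposition X}(5). The $2^n$ manifolds $X_\varepsilon$ are homeomorphic to $X$. By Lemma \ref{Lemma Gluck}, each $X_\varepsilon$ with $\varepsilon\neq0$ is the Gluck twist of $X$ on a single 2-sphere.

Suppose that $C'$ and $C''$ are smooth h-cobordisms from $X_\varepsilon$ to $X_{\varepsilon'}$ and to $X_{\varepsilon''}$, with $o(C')=o(C'')$. Their union along $X_\varepsilon$ is a smooth h-cobordism from $X_{\varepsilon'}$ to $X_{\varepsilon''}$ with $o=1$. Proposition \ref{Proposition Obstruction} gives $\varepsilon'=\varepsilon''$. So a smooth h-cobordism class contains $X_\varepsilon$ for at most $|\Out(\pi)|$ values of $\varepsilon$. By Proposition \ref{Proposition X}(4), the number of classes is at least
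\[\frac{2^n}{2c^2(nk_0+2)^2}.\]
The constants $c$ and $k_0$ do not depend on $n$. Choose $n$ so that this number is at least $N+1$, and take one $X_\varepsilon$ from each of $N$ classes that do not contain $X$.

\hfill $\square$

\subsection{Examples with infinite cyclic fundamental group: Proof of Theorem \ref{Theorem B}}
Let $K$ be the manifold (\ref{Definition K}). It is spin, since it embeds in $X$, and its homotopy type is given by Lemma \ref{Lemma Block}. The twist $\tau$ extends to a homeomorphism by Proposition \ref{Proposition Homeo}. If it extended to a diffeomorphism, then every $X_\varepsilon$ would be diffeomorphic to $X$, contrary to the proof of Theorem \ref{Theorem A}.

Akbulut and Ruberman \cite[Theorem A and Section 3]{AR} proved the following. If a diffeomorphism $\tau$ of $\partial K$ extends to a homeomorphism of $K$ but not to a diffeomorphism, then there is a homology cobordism $J$ from $\partial K$ to another 3-manifold such that $K\cup_{\id}J$ and $K\cup_\tau J$ are homotopy equivalent to $K$ and are not diffeomorphic. Put $K'=K\cup_{\id}J$. By Lemma \ref{Lemma Gluck}(1), $K\cup_\tau J$ is a Gluck twist of $K'$. The map $h\cup\id_J$ is a homeomorphism between the two.

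\hfill $\square$

\subsection{Stabilizations: Proof of Corollary \ref{Corollary C}}
There is a diffeomorphism $X_S\#\CP^2\to X\#\CP^2$ for every Gluck twist \cite[Exercise 5.2.7(b)]{GS}, \cite[Section 3]{KPR}. Reversing orientations gives the same for $\overline{\CP^2}$. If $X'$ and $X''$ are closed, a diffeomorphism $X'\times\R\to X''\times\R$ yields a smooth h-cobordism between them, namely the region between the image of $X'\times\{0\}$ and a distant copy of $X''$ \cite{HJ}. Theorem \ref{Theorem A} rules this out.

\hfill $\square$

\end{document}
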